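\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ppn}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{asn}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\la{\langle}
\def\ra{\rangle}
\def\eps{\varepsilon}
\def\mm{\mathsf{m}}
\def\cS{\mathcal{S}}
\def\cG{\mathcal{G}}
\def\cQ{\mathcal{Q}}
\def\bR{\bar R}
\def\psum{\mathop{{\sum}'}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sech}{sech}

\title{Free energy fluctuations of mixed $p$-spin models at critical and tricritical points}
\author{Claude}
\date{Autonomous unpublished manuscript}

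\begin{document}

\begin{abstract}
We determine the free energy fluctuations of zero-field Ising mixed $p$-spin models with nonnegative covariance at every continuous phase transition. The free energy always obeys a Gaussian CLT with variance $\frac16\log N$. For this class of models, this confirms the universality proposed by Du, Gong, Huang and Li, with no second moment hypothesis.

The centering is not universal. The free energy lies below its annealed value by $\frac1{12}\log N$ at an ordinary critical point, by $\frac7{60}\log N$ at a tricritical point, and by $\frac{11}{84}\log N$ in the only remaining case. The new constants come from the persistence exponent $1/4$ of integrated Brownian motion, which we identify as the scaling limit of the Franz--Parisi potential. We also solve the planted model throughout its tricritical window, of width $N^{-2/5}$. There the overlap is of order $N^{-1/5}$, and the rescaled log-likelihood ratio converges to the maximum of an integrated Brownian motion with polynomial drift.
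\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

Let $\xi(q)=\sum_{p\ge2}\beta_p^2q^p$ be a power series with radius of convergence larger than $1$. Set $\Sigma_N=\{-1,+1\}^N$ and $R(x,x')=x\cdot x'/N$. The mixed $p$-spin model is the centered Gaussian process $H$ on $\Sigma_N$ with covariance $N\xi(R(x,x'))$. We study its free energy, measured from the annealed value:
\[
F_N=\log\Big(2^{-N}\sum_{x\in\Sigma_N}e^{H(x)}\Big)-\frac N2\xi(1).
\]

The limit of $F_N/N$ is given by the Parisi formula \cite{Tal06,Pan14}. Much less is known about the law of $F_N$ at a phase transition. For the critical Sherrington--Kirkpatrick (SK) model, $\xi(q)=q^2/2$, Du and Huang \cite{DH} proved that
\begin{equation}\label{e:sk}
\Big(\frac{\log N}6\Big)^{-1/2}\Big(F_N+\frac1{12}\log N\Big)\to\mathcal N(0,1).
\end{equation}
Du, Gong, Huang and Li \cite{DGHL} obtained the same limit for critical symmetric perceptrons, and proposed that the variance $\frac16\log N$ is shared by a broad class of critical spin systems. Both proofs require the second moment of the partition function to be dominated by nearly orthogonal pairs. For a critical mixture, this fails as soon as $\beta_3\ne0$.

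\textbf{We show that the variance $\frac16\log N$ is universal among continuous transitions of mixed $p$-spin models, but that the limit theorem \eqref{e:sk} is not.} There are exactly three classes, and two of them have new exponents.

To state the result, let $z\sim\mathcal N(0,1)$ and define
\[
\psi(\rho)=\E\log\cosh(\rho+\sqrt\rho\,z)-\frac\rho2,\qquad \theta(q)=q\xi'(q)-\xi(q),\qquad \phi(q)=\psi(\xi'(q))-\frac12\theta(q).
\]
The function $\phi$ is the replica symmetric potential. The high-temperature phase, where $F_N/N\to0$, is described by the condition $\phi\le0$ on $[0,1]$; see \cite{Chen19}. As the temperature decreases, this condition breaks down either at some $q>0$ or at $q=0$. The transition is continuous if only the latter occurs.

\begin{asn}[Continuous transition]\label{a:main}
We impose the following hypotheses.
\begin{enumerate}[label=(\alph*)]
\item $\xi''(0)=1$, and $\phi(q)<0$ for all $q\in(0,1]$.
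\item $\xi\ge0$ on $[-1,1]$.
\end{enumerate}
\end{asn}

Part (b) is technical. Given (a), it holds whenever $\sum_{p\text{ odd}}\beta_p^2\le\frac12$.

\begin{lem}[Proved in \S\ref{ss:deferred}]\label{l:order}
Under Assumption~\ref{a:main}, $\phi(q)=-c_\xi q^k+O(q^{k+1})$ with $c_\xi>0$, and exactly one of the following holds:
\[
k=3,\ \ \beta_3^2<\tfrac13;\qquad\quad k=4,\ \ \beta_3^2=\tfrac13,\ \ \beta_4^2<\tfrac1{12};\qquad\quad k=5,\ \ \beta_3^2=\tfrac13,\ \ \beta_4^2=\tfrac1{12}.
\]
Every mixture $\xi(q)=\frac12q^2+\beta_3^2q^3+\beta_4^2q^4$ with $\beta_3^2\le\frac13$ and $\beta_4^2\le\frac1{12}$ satisfies the assumption.
\end{lem}

We call $k$ the order of the critical point. The points with $k=4$ are tricritical: there the continuous transition meets the discontinuous one.

\begin{thm}[Critical free energy CLT]\label{t:main}
Under Assumption~\ref{a:main}, let
\[
\gamma_k=\frac16-\frac1{4(2k-3)},\qquad\text{so that}\qquad \gamma_3=\frac1{12},\quad\gamma_4=\frac7{60},\quad\gamma_5=\frac{11}{84}.
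\]
Then, as $N\to\infty$,
\[
\Big(\frac{\log N}6\Big)^{-1/2}\big(F_N+\gamma_k\log N\big)\to\mathcal N(0,1)
\]
in distribution. Moreover $\Var F_N=(\frac16+o(1))\log N$ and $\E F_N=-\gamma_k\log N+O((\log\log N)^C)$, where $C$ depends only on $\xi$.
\end{thm}

Our second result concerns the planted model, also called the spiked matrix-tensor model. Let $(H_t)_{0\le t\le2}$ be the continuous centered Gaussian process with covariance $\min(t,t')N\xi(R(x,x'))$, and put
\[
W_t(x)=2^{-N}e^{H_t(x)-tN\xi(1)/2},\qquad Z_t=\sum_xW_t(x),\qquad G_t=W_t/Z_t.
\]
Thus $t$ is the squared inverse temperature and $F_N=\log Z_1$. Under the planted law $\P^*$, the signal $x^0$ is uniform on $\Sigma_N$ and
\[
H_t(x)=\tilde H_t(x)+tN\xi(R(x,x^0)),
\]
where $\tilde H$ is an independent unplanted process. Then $Z_t$ is the likelihood ratio and $G_t$ is the posterior law of $x^0$. Throughout, $I(u)=\int_0^uB(s)\,ds$ denotes an integrated standard Brownian motion, and
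\[
q_N=N^{-1/(2k-3)}.
\]

\begin{thm}[Planted scaling limit]\label{t:planted}
Suppose Assumption~\ref{a:main} holds with $k\in\{4,5\}$. Fix $\lambda\in\mathbb R$ and set $T=1+\lambda q_N^{k-2}$. The process
\[
V(u)=I(u)+\frac\lambda4u^2-c_\xi u^k,\qquad u\ge0,
\]
almost surely has a unique maximizer $u_*$, and $u_*,V(u_*)>0$. Under $\P^*$, with $x^1$ sampled from $G_T$,
\[
\Big(\frac{\log Z_T}{Nq_N^k},\ \frac{R(x^0,x^1)}{q_N}\Big)\to\big(V(u_*),u_*\big)\qquad\text{in distribution.}
\]
\end{thm}

\begin{rmk}
We treat only Gaussian disorder and Ising spins, and we do not consider discontinuous transitions. For the SK model itself, the error term $O(1)$ for the variance in \cite{DH} is sharper than ours.
\end{rmk}

\subsection{Applications of the main results}

By Lemma~\ref{l:order}, all three classes occur among mixtures of degree at most four.

\begin{ex}[The $2+3$ model]
Let $\xi(q)=\frac12q^2+\beta_3^2q^3$. For $0<\beta_3^2<\frac13$, the second moment $\E Z_1^2$ is exponentially large, and yet \eqref{e:sk} holds. At $\beta_3^2=\frac13$, the constant $\frac1{12}$ jumps to $\frac7{60}$. For $\beta_3^2>\frac13$, the potential $\phi$ is positive near $0$, so the model is already in its low-temperature phase.
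\end{ex}

\begin{ex}[Tricritical inference]
For $\xi(q)=\frac12q^2+\frac13q^3$ we have $c_\xi=\frac1{24}$. At signal strength $T=1+\lambda N^{-2/5}$, the planted log-likelihood ratio satisfies
\[
N^{-1/5}\log Z_T\to\max_{u\ge0}\Big\{I(u)+\frac{\lambda u^2}4-\frac{u^4}{24}\Big\},
\]
and $N^{1/5}R(x^0,x^1)$ converges to the maximizer.
\end{ex}

\begin{ex}[The most degenerate transition]
For $\xi(q)=\frac12q^2+\frac13q^3+\frac1{12}q^4$, the centering is $-\frac{11}{84}\log N$. The planted overlap, log-likelihood ratio and window have orders $N^{-1/7}$, $N^{2/7}$ and $N^{-3/7}$.
\end{ex}

\subsection{Proof method: comparison with a persistence probability}

We compare $Z_1$ with the partition function at a slightly higher temperature. Set
\[
t_0=1-N^{-1/3}(\log N)^{10},\qquad \pi_N=(N^{1/3}q_N)^{-1/4}=N^{1/12-\gamma_k}.
\]
Up to a constant factor, $\pi_N$ is the probability that $I$ stays below $1$ until time $N^{1/3}q_N$.

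\begin{thm}[Comparison]\label{t:compare}
Under Assumption~\ref{a:main}, there is $C$ such that for large $N$,
\[
\E\big|\log Z_1-\log Z_{t_0}-\log\pi_N\big|\le(\log\log N)^C,\qquad \Var(\log Z_1)\le\tfrac16\log N+(\log\log N)^C.
\]
\end{thm}

\begin{thm}[Near-critical CLT]\label{t:bulk}
Under Assumption~\ref{a:main}, the limit \eqref{e:sk} holds with $\log Z_{t_0}$ in place of $F_N$. Moreover $\E\log Z_{t_0}=-\frac1{12}\log N+O(\log\log N)$ and $\Var(\log Z_{t_0})=O(\log N)$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Theorems~\ref{t:compare} and \ref{t:bulk} give the CLT, the mean, and the upper bound on the variance. The lower bound follows from the CLT, by Fatou's lemma applied to the difference of two independent copies of $F_N$.
\end{proof}

\subsection{Related work}

At high temperature, the SK free energy has Gaussian fluctuations of order one \cite{ALR,CN}. The critical variance was predicted by Aspelmeier \cite{Asp} and established in \cite{DH}, after progress in \cite{Tal11,CL,DK,Sch}; see \cite{YChen} for a second proof. Later work identified the critical overlap law \cite{DH2} and the fluctuations in the critical window \cite{CLSX}. The critical spherical SK model was treated earlier by Landon \cite{Lan}. For the SK model, Theorem~\ref{t:bulk} is contained in \cite{DK}.

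For planted models, El Alaoui, Krzakala and Jordan \cite{EKJ} found the fluctuations of the likelihood ratio strictly below the threshold. The change from continuous to discontinuous transitions in inference problems is discussed in \cite{RSZ}. The free energy at fixed overlap with a reference configuration was introduced by Franz and Parisi \cite{FP}, and its fluctuations near a discontinuous dynamical transition were studied by replica methods in \cite{FPRR}. We are not aware of an earlier proof or prediction of the constants $\gamma_4,\gamma_5$ or of the limit in Theorem~\ref{t:planted}.

The factor $\pi_N$ is analogous to the Seneta--Heyde normalization of a critical branching random walk \cite{AS}. In that setting the spine is a random walk, whose persistence exponent is $1/2$.

\subsection{Relation to the reweighted moment method and proof discussion}

In \cite{DH,DGHL}, the ratio of the normalized partition function to that of a critical quadratic spherical model tends to $1$. Theorem~\ref{t:main} shows that this principle has a boundary. Combined with \cite{Lan}, it implies that the ratio of $Z_1$ to the normalized critical spherical SK partition function is $N^{-1/30+o(1)}$ in probability for $k=4$, and $N^{-1/21+o(1)}$ for $k=5$.

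Our proof uses no random matrix theory, and draws on several known methods.
\begin{itemize}
\item The fractional moment form of Guerra's bound comes from \cite{Gue,Tal07}. Using such bounds to localize planted overlaps before a cavity argument follows \cite{EKJ}.
\item The cavity interpolation, and the triangular structure of its linearization, are from \cite{Tal11}.
\item The martingale viewpoint is from \cite{CN}. The lines along which we interpolate are characteristics of the Hamilton--Jacobi equation of \cite{Mou}.
\item The use of Ehrhard's inequality for lower tails is from \cite{PV}. Gaussian convexity was used to bound the critical variance in \cite{Sch,YChen}.
\end{itemize}
The new ingredients are a strong approximation of the Franz--Parisi potential (Proposition~\ref{p:approx}), a correlation inequality that turns persistence into a free energy bound (Lemma~\ref{l:pitt}), and a scaling identity relating systems of different sizes (Proposition~\ref{p:scaling}).

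\section{Proof overview}

\subsection{Planting identities}

By the Gaussian change of measure formula, if $f\ge0$ depends on $H$ only up to time $t$, then
\begin{equation}\label{e:plant}
\E^*f(x^0,H)=\E\sum_xW_t(x)f(x,H).
\end{equation}
We also use side information $y=hx^0+\sqrt h\,g$, where $h\ge0$ and $g\sim\mathcal N(0,\mathrm{Id}_N)$ is independent of everything else. Let $Z_{t,h}$ and $G_{t,h}$ be the total mass and the normalization of the weights $W_t(x)e^{y\cdot x-hN/2}$. Identity \eqref{e:plant} extends to these weights, with $y=\sqrt h\,g$ on the unplanted side. Hence $G_{t,h}$ is the posterior law given $(H_t,y)$. In particular, if $x^1,x^2,\dots$ are sampled from it, then $x^0,x^1,x^2,\dots$ are exchangeable.

We write $R_{ab}=R(x^a,x^b)$ and use $\la\cdot\ra$ for Gibbs averages. The contribution of $\{x:R(x,x^0)=r\}$ to $Z_{t,h}$ is denoted $Z_{t,h}(r)$, or $Z_t(r)$ if $h=0$. It vanishes unless $r\in\cQ_N=\{-1,-1+\frac2N,\dots,1\}$.

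\subsection{Comparison strategy}

This subsection is informal and is not used in the proofs. For $k\ge4$ and small $q\gg N^{-1/3}$, the planted model behaves as if
\begin{equation}\label{e:heur}
\log Z_1(q)\approx N\phi(q)+\sqrt N\,I(q).
\end{equation}
The two terms have sizes $Nq^k$ and $\sqrt{Nq^3}$, which balance at $q=q_N$. This explains Theorem~\ref{t:planted}.

In the unplanted model, $Z_1$ is rarely large. By \eqref{e:plant}, a typical sample therefore contains only configurations around which the potential \eqref{e:heur} stays negative for $N^{-1/3}\ll q\ll q_N$. These carry a fraction of about $\pi_N$ of the first moment, which explains Theorem~\ref{t:compare}.

To see where $I$ comes from, put $\tau=1-t$ and follow $\log Z_{t,h}$, averaged over $g$, along the line $h=\tau\xi'(q)$. Up to a deterministic drift, this is nearly a martingale. The covariation of two such martingales, for $q'\le q$, is governed by the overlap $p_\tau$ between two posteriors with independent side information. When $\beta_3^2=\frac13$, the cavity equation for this overlap factorizes as
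\begin{equation}\label{e:p}
\tau p_\tau=(q-p_\tau)(q'-p_\tau),\qquad 0<p_\tau<q'.
\end{equation}
For the solution of \eqref{e:p}, Fubini's theorem gives the exact identity
\begin{equation}\label{e:Gamma}
\frac12\int_0^\infty p_\tau^2\,d\tau=\int_0^{q'}(q-p)(q'-p)\,dp=\E[I(q)I(q')].
\end{equation}

\subsection{Notation and standard tools}

Assumption~\ref{a:main} is in force from now on, and $N$ is large. We always write $\tau=1-t$, and set
\[
L=\log N,\qquad K=L^{24},\qquad q_-=L^AN^{-1/3},\qquad q_+=Lq_N,\qquad \omega=\omega(q)=Nq^3.
\]
Here $A\ge100$ is a sufficiently large constant depending only on $\xi$. Constants $c,C$ depend only on $\xi$ and $\lambda$. We write $X\lesssim Y$ if $X\le L^CY$ with $C$ \emph{not depending on $A$}. Since $\omega\ge L^{3A}$ for $q\ge q_-$, such a factor $L^C$ is smaller than any prescribed power of $\omega$ once $A$ is large.

A quantity is \emph{negligible} if it is $O(N^{-D})$ for every $D$, uniformly in the parameters. An event holds with overwhelming probability (w.o.p.) if its complement has negligible probability. We use freely that $|X|\le e\|X\|_m$ w.o.p.\ when $m\ge L^2$, and that a continuous martingale started from $0$ whose bracket is at most $v$ w.o.p.\ is bounded by $L\sqrt v$ w.o.p.

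We quote the following results. Gaussian fields are centered and indexed by a finite set.
\begin{enumerate}[label=(G\arabic*)]
\item\label{G1} (Kahane \cite{Kah}.) Suppose the covariance of $X$ is entrywise at least that of $Y$. For every finite measure $\mu$ and concave $f:[0,\infty)\to[0,\infty)$, we have $\E f(\int e^{X-\E X^2/2}d\mu)\le\E f(\int e^{Y-\E Y^2/2}d\mu)$.
\item\label{G2} (Pitt \cite{Pitt}.) If all covariances of $X$ are nonnegative, then any two bounded decreasing functions of $X$ are nonnegatively correlated.
\item\label{G3} (Ehrhard \cite{Ehr}.) If $F$ is a convex function of $X$, then the standard normal quantile of $\P(F\le u)$ is a concave function of $u$.
\item\label{G4} (Chen \cite[Theorem 1]{Chen23}.) If $F$ is a convex Lipschitz function of $X$, then $s\mapsto s^{-1}\log\E e^{sF}$ is convex. In particular, it is at least $\E F+\frac s2\Var F$.
\item\label{G5} (Goldman, Sinai, Isozaki--Watanabe \cite{Gol,Sin,IW}; see \cite[\S3.2]{AuS}.) For $U\ge1$, the probability that $I\le1$ on $[0,U]$ lies between $cU^{-1/4}$ and $CU^{-1/4}$.
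\end{enumerate}

\subsection*{Organization of the paper}
\begin{itemize}
\item \S\ref{s:compare} deduces Theorem~\ref{t:compare} from a persistence estimate and a scaling identity.
\item \S\ref{s:moments} gives fractional moment bounds, which localize the overlaps.
\item \S\ref{s:cavity} develops the cavity expansion, and proves Theorem~\ref{t:bulk} and the scaling identity.
\item \S\ref{s:overlaps} proves sharp overlap estimates, including \eqref{e:p}.
\item \S\ref{s:brownian} makes \eqref{e:heur} precise, and proves the persistence estimate and Theorem~\ref{t:planted}.
\end{itemize}

\section{Proof of the comparison theorem}\label{s:compare}

\subsection{Inputs to the proof}

Set $\Phi=(Z_{t_0}+N^{-1})^{-1}$ and $t_1=1-L^{-2A}N^{-1/3}$.

\begin{ppn}[Proved in \S\ref{ss:persist}]\label{p:persist}
The following estimates hold.
\begin{enumerate}[label=(\alph*)]
\item The event $\mathcal E=\{\sum_{|r|>q_-}Z_1(r)\le e^{-L^A}\}$ satisfies $\P^*(\mathcal E)\ge L^{-C}\pi_N$.
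\item $\E^*\big[(1+\Phi)\mathbf 1\{\log Z_1\le L^3\}\big]\le L^C\pi_N$.
\end{enumerate}
\end{ppn}

The next input improves a polylogarithmic bound, valid at all system sizes, to a nearly sharp one.

\begin{ppn}[Proved in \S\ref{ss:scaling}]\label{p:scaling}
Suppose that $\E F_n\ge-(\log n)^{C_0}$ for all large $n$, where $C_0\ge1$. Then $\E\log Z_{t_1}=-L/12+O((\log L)^{C_0})$.
\end{ppn}

\begin{lem}[Proved in \S\ref{ss:deferred}]\label{l:tail}
If $D\ge1$ and $\P(\log Z_t\le-D)\le\frac12$, then
\[
\P\big(\log Z_t\le-3D(1+s)\big)\le e^{-s^2/2}\qquad\text{for all }s\ge0.
\]
The hypothesis holds for $D=2-2\E\log Z_t$.
\end{lem}

\subsection{Completion of the proof}

The following lemma takes the place of a second moment calculation.

\begin{lem}\label{l:pitt}
For every $t\le1$,
\[
\E\bigg[\frac{Z_t}{e^{\tau Nq_-^2}Z_1+e^{-L^A}}\bigg]\le\frac1{\P^*(\mathcal E)}.
\]
\end{lem}

\begin{proof}
Under $\P^*$, define $Z^\circ$ like $Z_1$, but from the Hamiltonian $\tilde H_1+tN\xi(R(\cdot,x^0))$, in which the signal is planted only up to time $t$. Since $\xi(r)\le q_-^2$ for $|r|\le q_-$, on $\mathcal E$ we have
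\[
Z_1\le Y:=e^{\tau Nq_-^2}Z^\circ+e^{-L^A}.
\]
By symmetry we may fix $x^0$. Both $\mathbf 1_{\mathcal E}$ and $1/Y$ are bounded decreasing functions of $\tilde H_1$, whose covariances are nonnegative by Assumption~\ref{a:main}(b). By \eqref{e:plant} and \ref{G2},
\[
1=\E^*[1/Z_1]\ge\E^*[\mathbf 1_{\mathcal E}/Y]\ge\P^*(\mathcal E)\,\E^*[1/Y].
\]
Finally, by \eqref{e:plant}, the law of $Z^\circ$ is that of $Z_1$ under the measure $Z_t\,d\P$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:compare}]
\emph{Step 1: a crude bound.} Apply Lemma~\ref{l:pitt} at $t=t_0$. Its right side is at most $N$, and $Z_{t_0}\ge1/N$ with probability $1-o(1)$ by Theorem~\ref{t:bulk}. By Markov's inequality, with probability $1-o(1)$,
\[
e^{L^{2A+10}}Z_1+e^{-L^A}\ge N^{-3},
\]
and hence $\log Z_1>-L^{2A+11}$. Lemma~\ref{l:tail} gives $\E F_N\ge-L^{2A+12}$. This holds for all large $N$, so Proposition~\ref{p:scaling} applies. Writing $\ell$ for a quantity of the form $(\log L)^C$, we obtain
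\begin{equation}\label{e:means}
\big|\E\log Z_{t_1}-\E\log Z_{t_0}\big|\le\ell.
\end{equation}

\emph{Step 2: the lower bound.} Define
\[
X_1=\log\frac{Z_{t_1}}{Z_{t_0}},\qquad X_2=\log\frac{\pi_NZ_{t_1}}{Z_1+e^{-L^A}}.
\]
Since $Z_t$ is a martingale, $\E e^{X_1}=1$. Since $(1-t_1)Nq_-^2=1$, Lemma~\ref{l:pitt} and Proposition~\ref{p:persist}(a) give $\E e^{X_2}\le L^C$. Every integrable $X$ satisfies
\begin{equation}\label{e:L1}
\E|X|=2\E X_+-\E X\le2\log(1+\E e^X)-\E X.
\end{equation}
Thus $\E|X_1|\le\ell$ by \eqref{e:means}. With probability $1-o(1)$ we now have $\log Z_{t_1}\ge-L$ and $X_2\le L$, and therefore $\log Z_1>-4L$. Lemma~\ref{l:tail} with $D=4L$ then yields
\begin{equation}\label{e:eps}
\E\log(Z_1+e^{-L^A})=\E\log Z_1+o(1).
\end{equation}

\emph{Step 3: the upper bound.} By \eqref{e:plant}, Proposition~\ref{p:persist}(b) and $\Phi\le N$,
\[
\E\big[\Phi\min(Z_1,e^{L^2})\big]=\E^*\big[\Phi\min(1,e^{L^2}/Z_1)\big]\le L^C\pi_N.
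\]
We have $\E(\log Z_1-L^2)_+\le e^{-L^2}$. Also $-\E\log\Phi=\E\log Z_{t_0}+O(1)$, by Theorem~\ref{t:bulk} and Chebyshev's inequality. Jensen's inequality therefore gives
\[
\E\log Z_1\le\E\log Z_{t_0}+\log\pi_N+C\log L.
\]
With \eqref{e:means} and \eqref{e:eps}, this shows $\E X_2\ge-\ell$, so $\E|X_2|\le\ell$ by \eqref{e:L1}. The bounds on $X_1$ and $X_2$, together with \eqref{e:eps}, prove the first claim.

\emph{Step 4: the variance.} Let $s=1-1/L$. Splitting according to whether $Z_1\le N^{-2}$, $Z_1>e^{L^3}$, or neither, and using \eqref{e:plant} in the last two cases, we find
\[
\E Z_1^s\le N^{-1}+e^{-L^2}+e^2\,\P^*(\log Z_1\le L^3)\le L^C\pi_N.
\]
By \ref{G4} and the first claim, $\frac s2\Var(\log Z_1)\le s^{-1}\log\E Z_1^s-\E\log Z_1\le L/12+\ell$.
\end{proof}

\subsection{Deferred proofs}\label{ss:deferred}

\begin{proof}[Proof of Lemma~\ref{l:tail}]
Let $w(u)$ be the normal quantile of $\P(\log Z_t\le u)$, which is concave by \ref{G3}. We have $w(-D)\le0$. Since $\P(\log Z_t>2)\le e^{-2}$, we also have $w(2)\ge1$. Hence $w(-D-s(D+2))\le-s$, which proves the tail bound. The last claim follows from Markov's inequality and $\E(\log Z_t)_+\le\E Z_t=1$.
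\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:order}]
Let $\mm=2\psi'$ and
\[
u_j(\rho)=\E\sech^{2j}(\rho+\sqrt\rho\,z)=e^{-\rho/2}\,\E\sech^{2j-1}(\sqrt\rho\,z).
\]
Gaussian integration by parts gives $\mm(\rho)=\E\tanh(\rho+\sqrt\rho\,z)=1-u_1$, as well as $u_1'=-u_2$ and $u_2'=4u_2-6u_3$. In particular $\psi''>0$, and
\begin{equation}\label{e:phi'}
\phi'(q)=\tfrac12\xi''(q)\big(\mm(\xi'(q))-q\big).
\end{equation}
The Taylor series of $\sech$ gives
\[
\mm(\rho)=\rho-\rho^2+\tfrac53\rho^3-\tfrac{13}3\rho^4+\tfrac{227}{15}\rho^5+O(\rho^6),\qquad \mm^{-1}(q)=q+q^2+\tfrac13q^3+q^4-\tfrac95q^5+O(q^6).
\]
Near $0$, the function $\phi'$ has the same sign and order of vanishing as $\xi'-\mm^{-1}$. If the two series agreed through degree $4$, their difference would be positive in degree $5$, contradicting $\phi<0$. So they first differ in some degree $k-1\in\{2,3,4\}$, where $\xi'$ has the smaller coefficient. This is the first claim.

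For the second, Cauchy--Schwarz gives
\[
\Big(\frac{u_2-\frac45u_1}{u_1^6}\Big)'=\frac{6(u_2^2-u_1u_3)}{u_1^7}\le0,
\]
so $u_2\le\frac45u_1+\frac15u_1^6$. Substituting $u_1=1-\mm$ and $u_2=\mm'$, we get for $\rho>0$
\[
(1+\mm)^2\,\mm'\le1-\tfrac15\mm^4\big(10-4\mm-4\mm^2+4\mm^3-\mm^4\big)<1.
\]
Integrating, $\mm+\mm^2+\frac13\mm^3<\rho$. The stated mixtures satisfy $\xi'(q)\le q+q^2+\frac13q^3$, so $\mm(\xi'(q))<q$ and $\phi'<0$ on $(0,1]$. They are also nonnegative on $[-1,1]$.
\end{proof}

\section{Fractional moment bounds}\label{s:moments}

For $r\in[0,1]$, let $\Delta_r(u)=\xi(u)-u\xi'(r)+\theta(r)$. This is nonnegative on $[-1,1]$: by convexity for $u\ge0$, and by Assumption~\ref{a:main}(b) for $u<0$. Hence \ref{G1} gives, for $\sigma\ge0$ and $\mu,f$ as there,
\begin{equation}\label{e:kahane}
\E f\Big(e^{\sqrt v z-v/2}\int e^{H_\sigma(x)-\sigma N\xi(1)/2}\,d\mu\Big)\le\E f\Big(\int e^{\sqrt b\,g\cdot x-bN/2}\,d\mu\Big),
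\end{equation}
where $v=\sigma N\theta(r)$, $b=\sigma\xi'(r)$, and $z$ is an independent standard Gaussian.

\begin{lem}\label{l:moments}
Let $t\in[0,2]$, $h\in[0,\xi'(1)]$, $r\in[0,1]$ and $s\in(0,1]$. With $\rho=h+t\xi'(r)$, put
\[
\Psi(r)=\psi(\rho)-\tfrac t2\theta(r),\qquad \Upsilon(r)=\tfrac14\rho^2-\tfrac t2\theta(r)+C\rho^3.
\]
Then
\[
\log\E^*Z_{t,h}^{-s}\le N\big(-s\Psi(r)+s^2\Upsilon(r)\big),\qquad \log\E^*Z_{t,h}(r)^s\le N\big(s\Psi(r)+s^2\Upsilon(r)\big).
\]
Moreover, $Z_{t,h}(-r)$ has the same law as $e^{-N(t\xi(r)-t\xi(-r)+2hr)}Z_{t,h}(r)$.
\end{lem}

\begin{proof}
Let $\Lambda=\log\cosh(\rho+\sqrt\rho\,z)-\rho/2$. Then $|\Lambda|\le C(1+|z|)$ and $\Lambda=\frac\rho2(z^2-1)+\rho^{3/2}z+O(\rho^2(1+z^4))$. So for $|s'|\le1$, the variance of $\Lambda$ under the tilt $e^{s'\Lambda}$ is at most $\rho^2/2+C\rho^3$. Therefore
\begin{equation}\label{e:scalar}
\log\E e^{\pm s\Lambda}\le\pm s\psi(\rho)+s^2(\rho^2/4+C\rho^3).
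\end{equation}
We apply \eqref{e:kahane} with $\sigma=t$, conditionally on the side information. The choice $f(w)=w^{1-s}$ gives
\[
\E^*Z_{t,h}^{-s}=\E Z_{t,h}^{1-s}\le e^{s(1-s)v/2}\big(\E e^{-s\Lambda}\big)^N.
\]
On $\{R(x,x^0)=r\}$, the planted terms equal $N(t\xi(r)+hr)=N\rho r-v$. The choice $f(w)=w^s$ gives
\[
\E^*Z_{t,h}(r)^s\le e^{s(1-s)v/2-sv}\,\E\Big(2^{-N}\sum_{R(x,x^0)=r}e^{(\rho x^0+\sqrt\rho\,g)\cdot x-\rho N/2}\Big)^s\le e^{-s(1+s)v/2}\big(\E e^{s\Lambda}\big)^N.
\]
Both bounds now follow from \eqref{e:scalar}. The last claim holds because the law of the noise is invariant under $x\mapsto-x$.
\end{proof}

Suppose $t\le1$ and $h=\tau\xi'(q)$ with $q\in[0,1]$. Then $\rho$ is a convex combination of $\xi'(r)$ and $\xi'(q)$. Since $\psi''\ge c$ on $[0,\xi'(1)]$ and $\xi''\ge1$ on $[0,1]$,
\begin{equation}\label{e:Psi}
\Psi(r)-\Psi(q)\le t\big(\phi(r)-\phi(q)-c\tau(r-q)^2\big),\qquad \Upsilon(r)\le C(tr^3+\tau q^2).
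\end{equation}
We also note that, since $w\le w^{s/2}$ on $[0,1]$,
\begin{equation}\label{e:CS}
\E^*G_{t,h}(R_{01}=r)\le\big(\E^*Z_{t,h}(r)^s\ \E^*Z_{t,h}^{-s}\big)^{1/2}.
\end{equation}

\begin{cor}\label{c:zero}
The following hold under $\P^*$.
\begin{enumerate}[label=(\alph*)]
\item For $t<1$ and $u>0$, we have $\E^*G_t(|R_{01}|\ge u)\le(N+1)e^{-cN\tau u\min(u,\tau)}$. If $N\tau^3\ge L^2$, then $Z_t\le e^{L^3}$ w.o.p.
\item If $k=3$, then w.o.p.\ $\log Z_1(r)\le-L^{2A}$ for all $|r|\ge q_-$.
\item If $k\ge4$ and $T=1+\lambda q_N^{k-2}$, then w.o.p.\ $\log Z_T(r)\le-L^{2A}$ for all $r\notin(-q_-,q_+/2)$, and $\log Z_T(r)\le L^{4A}$ for all $|r|\le2q_-$.
\end{enumerate}
\end{cor}

\begin{proof}
(a) For $t$ below a small constant, $\E^*Z_t(r)\le e^{N(t\xi(r)-r^2/2)}\le e^{-Nr^2/4}$, and we take $s=1$. For larger $t$, we use Lemma~\ref{l:moments} and \eqref{e:Psi} with $q=0$ and $s=c'\min(1,\tau/|r|)$, where $c'$ is small. In both cases,
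\[
\E^*Z_t(r)^s\le e^{-cN\tau|r|\min(|r|,\tau)}.
\]
Since $\E^*Z_t^{-s}=\E Z_t^{1-s}\le1$, the first claim follows from \eqref{e:CS}. If $N\tau^3\ge L^2$, Markov's inequality gives $Z_t(r)\le e^{L^2}$ w.o.p.\ for $|r|\le\tau$, and $Z_t(r)\le1$ w.o.p.\ otherwise.

(b), (c) Take $T=1$ if $k=3$. Since $\phi(r)\le-cr^k$ on $[0,1]$, Lemma~\ref{l:moments} gives, for $r\ge0$,
\begin{equation}\label{e:T}
\log\E^*Z_T(r)^s\le Ns\big(-cr^k+C|T-1|r^2+Csr^3\big).
\end{equation}
Let $r\ge q_-$ if $k=3$, and $r\ge q_+/2$ if $k\ge4$. Then $|T-1|r^2=o(r^k)$. Taking $s=c'r^{k-3}$ shows that $\log Z_T(r)\le-cNr^k/4$ except with probability $e^{-c''Nr^{2k-3}}$, which is negligible. By the last part of Lemma~\ref{l:moments}, the same holds for $-r$. This proves (b).

For $k\ge4$ we have $|T-1|\le CN^{-2/5}=o(q_-)$ and $\xi(r)-\xi(-r)\ge\frac23r^3$. So for $r\ge q_-$ and a small constant $s$, we get $\E^*Z_T(-r)^s\le e^{-sNr^3/2}$, and Markov's inequality applies. For $|r|\le2q_-$, use \eqref{e:T} with $s=1$.
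\end{proof}

\begin{lem}\label{l:apriori}
Let $k\ge4$, $q\in[q_-,q_+]$, $\tau\in[q/K,1]$ and $h=\tau\xi'(q)$. Then
\[
\E^*G_{t,h}\big(t|R_{01}-q|>\tau\omega^{-1/8}\big)\le e^{-\omega^{1/5}}.
\]
\end{lem}

\begin{proof}
Let $r\in\cQ_N$ and $d=|r-q|$. Lemma~\ref{l:moments}, \eqref{e:Psi}, \eqref{e:CS} and $\phi\le0$ give
\[
2\log\E^*G_{t,h}(R_{01}=r)\le-cNst\tau d^2+Ns|\phi(q)|+CNs^2(td^3+q^3+\tau q^2).
\]
For $r<0$ we used here that $h\ge\tau q$ and $(|r|-q)^2+4q|r|=d^2$.

Choose $s=[N(td^3+q^3+\tau q^2)]^{-1/2}$. The last term is then a constant. The middle term is at most $CN^{1/2}q^{k-3/2}\lesssim1$. Since $q\lesssim\tau$, if $td>\tau\omega^{-1/8}$ then
\[
Nst\tau d^2\gtrsim\min\big(\tau\sqrt{Ntd},\ td^2\sqrt{N\tau}/q\big)\gtrsim\min(\omega^{7/16},\omega^{1/4}).
\]
Summing over $r$ proves the claim, for $A$ large.
\end{proof}

\section{The cavity expansion and the unplanted model}\label{s:cavity}

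\subsection{Cavity identities}

We treat three settings together, always with $t\le1$.
\begin{itemize}
\item One unplanted system $G_t$.
\item One planted system $G_{t,h}$.
\item Two planted systems $G_{t,h},G_{t,h'}$ with the same $(x^0,H_t)$ and independent noises $g,g'$.
\end{itemize}
Let $\nu$ denote expectation over the disorder and the replicas, and $\|\cdot\|_m$ the norm of $L^m(\nu)$.

Write $\eps_a$ for the last spin of $x^a$, and $\bR_{ab}=R_{ab}-\eps_a\eps_b/N$. Split the Gaussian part of $H_t$ into its even and odd parts in the last spin. These are independent, with covariances
\[
\tfrac{tN}2\big[\xi(\bR_{ab}+\tfrac1N)+\xi(\bR_{ab}-\tfrac1N)\big]\qquad\text{and}\qquad \eps_a\eps_b\,\tfrac{tN}2\big[\xi(\bR_{ab}+\tfrac1N)-\xi(\bR_{ab}-\tfrac1N)\big].
\]
For $a\ne b$, define
\[
Q_{ab}=\tfrac{tN}2\big[\xi(\bR_{ab}+\tfrac1N)-\xi(\bR_{ab}-\tfrac1N)\big]+h_{ab}=t\xi'(\bR_{ab})+h_{ab}+O(N^{-2}).
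\]
Here $h_{ab}=0$ if $a,b$ are replicas of different systems. Otherwise $h_{ab}$ is the side information strength of the system involved; the label $0$ belongs to no system. Including the side information, the odd part of the noise has covariance $\eps_a\eps_bQ_{ab}$, and the odd part of the planted term is $\eps_0\eps_aQ_{0a}$.

For $s\in[0,1]$, define $\nu_s$ by multiplying the odd noise by $\sqrt s$ and the odd planted term by $s$. Then $\nu_1=\nu$. Under $\nu_0$, the last spins are uniform and independent of each other and of the remaining spins.

Let $f$ be a function of a bounded set $\cS$ of replicas, which includes $0$ in the planted settings. The symbol $\sum'_c$ denotes the sum over $c\in\cS$ plus, for each system having $n$ replicas in $\cS$, the term in which $c$ is a new replica of that system, with weight $-n$. In iterated sums, new replicas are added to $\cS$ before the next sum is formed. Gaussian integration by parts gives the usual formula
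\begin{equation}\label{e:deriv}
\frac d{ds}\nu_s(f)=\frac12\psum_c\ \psum_{d\ne c}\nu_s(f\eps_c\eps_dQ_{cd}).
\end{equation}
As the $Q_{cd}$ are bounded, Gr\"onwall's inequality gives $\nu_s(|f|)\le C\nu(|f|)$. We write $|Q|$ for the maximum of $|Q_{cd}|$ over the boundedly many pairs that occur in a calculation.

\begin{lem}\label{l:cavity}
Suppose $f$ does not depend on the last spins, and let $a\ne b$ be in $\cS$. Then
\begin{align}
\nu_s(f)&=\nu_0(f)+O\big(\nu(|f||Q|^2)\big),\label{e:cav0}\\
\nu_s(f\eps_a\eps_b)&=\nu_0\Big(f\Big[sQ_{ab}+s^2\psum_{c\ne a,b}Q_{ac}Q_{cb}\Big]\Big)+O\big(\nu(|f||Q|^3)\big).\label{e:cav1}
\end{align}
There is a polynomial $P_{ab}=Q_{ab}+\sum'_{c\ne a,b}Q_{ac}Q_{cb}+(\text{a cubic form in }Q)$, depending only on the labels, such that
\begin{equation}\label{e:cav2}
\nu(f\eps_a\eps_b)=\nu(fP_{ab})+O\big(\nu(|f||Q|^4)\big).
\end{equation}
For one planted system, $P_{ab}=\mm(\rho)+O(\rho^4)$ when all $Q_{cd}$ equal $\rho\ge0$.
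\end{lem}

\begin{proof}
Expand at $s=0$ using \eqref{e:deriv}. The $j$th derivative is a sum over sequences of $j$ pairs of replicas, and is $O(\nu(|f||Q|^j))$. At $s=0$, a term survives only if every $\eps_c$ occurs to an even power. For $f$, no single pair survives. For $f\eps_a\eps_b$, the survivors with $j\le2$ are the pair $\{a,b\}$, and the pairs $\{a,c\},\{c,b\}$ in either order. This gives \eqref{e:cav0} and \eqref{e:cav1}.

Expanding both $\nu(f\eps_a\eps_b)$ and $\nu(f[Q_{ab}+\sum'Q_{ac}Q_{cb}])$ through degree three in $Q$ shows that they differ by $\nu_0$ of $f$ times a fixed cubic form, up to the error in \eqref{e:cav2}. By \eqref{e:cav0}, we may replace $\nu_0$ by $\nu$ in that term. The last claim is \eqref{e:cav2} for $f=1$, $t=0$ and $h=\rho$.
\end{proof}

\begin{lem}\label{l:stein}
Let $X=\sum\alpha_{ab}R_{ab}-\alpha$ and $Y=\sum\alpha_{ab}(R_{ab}-P_{ab})$, where the sums run over pairs in $\cS$ and the coefficients are bounded. Suppose $Y=\mu X+E$, where $\mu\ge\tau/4$ pointwise. Then for every even $m$,
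\[
\|X\|_m\le\frac C\tau\Big(\|E\|_m+\big\||Q|^4\big\|_m\Big)+\frac{Cm}{\sqrt{N\tau}}.
\]
\end{lem}

\begin{proof}
We may assume $\|X\|_m\ge m/N$, so that $(\|X\|_m+C/N)^j\le C'\|X\|_m^j$ for $j\le m$. By symmetry between sites,
\[
\nu(X^{m-1}Y)=\sum\alpha_{ab}\,\nu\big(X^{m-1}(\eps_a\eps_b-P_{ab})\big).
\]
Replacing $R$ by $\bR$ inside $X$ changes the right side by at most $CmN^{-1}\|X\|_m^{m-2}$. After this replacement, \eqref{e:cav2} applies. By H\"older's inequality,
\[
\frac\tau4\|X\|_m^m\le C\|X\|_m^{m-1}\Big(\|E\|_m+\big\||Q|^4\big\|_m\Big)+\frac{Cm}N\|X\|_m^{m-2},
\]
and the claim follows.
\end{proof}

\subsection{Proof of the near-critical CLT}

For the rest of this section, $\nu$ refers to the unplanted system. Let $D=2-2\E\log Z_t$. Lemma~\ref{l:tail} with $s=L$, identity \eqref{e:plant} and Corollary~\ref{c:zero}(a) give
\begin{equation}\label{e:nulltail}
\nu(|R_{12}|\ge u)\le e^{-L^2/2}+\exp\big(CLD-cN\tau u\min(u,\tau)\big).
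\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:bulk}]
By It\^o's formula, $\log Z_t=\mathcal M_t-\frac12[\mathcal M]_t$, where $\mathcal M$ is a continuous martingale with $d[\mathcal M]_t=N\la\xi(R_{12})\ra dt$. In particular, $\E\log Z_t$ is continuous and nonincreasing. Let $t_*$ be the largest $t\le t_0$ with $\E\log Z_t\ge-L$.

Fix $t\le t_*$ and put $u=L^2/\sqrt{N\tau}\le\tau$. By \eqref{e:nulltail}, $|R_{12}|\le u$ w.o.p. Let $f=N\tau R_{34}^2-1$, which is then $O(L^4)$ w.o.p. By symmetry between sites,
\[
\nu(fR_{12}^2)=N^{-1}\nu(f)+\nu(f\eps_1\eps_2\bR_{12}).
\]
Write $f=\bar f+2\tau\eps_3\eps_4\bR_{34}$, where $\bar f$ does not depend on the last spins. The contribution of the second summand to $\nu_s(f\eps_1\eps_2\bR_{12})$ vanishes at $s=0$, so it is $O(u^3)$ by \eqref{e:deriv}. By \eqref{e:cav2}, the contribution of $\bar f$ at $s=1$ is $t\nu(fR_{12}^2)+O(L^4u^3)$. Rearranging,
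\[
\E\big\la N\tau R_{12}^2-1\big\ra^2=O(NL^4u^3)=O\big(L^{10}(N\tau^3)^{-1/2}\big).
\]
Hence $\|N\la\xi(R_{12})\ra-\frac1{2\tau}\|_2\le CL^5\tau^{-1}(N\tau^3)^{-1/4}$. The integral of this bound over $t\le t_0$ is $O(L^{-5/2})$. So
\[
[\mathcal M]_{t_*}=-\tfrac12\log(1-t_*)+o(1)\qquad\text{in }L^2.
\]
In particular $\E\log Z_{t_*}>-L$, which forces $t_*=t_0$. Thus $[\mathcal M]_{t_0}=\frac16L-5\log L+o(1)$ in $L^2$. All the claims follow, the CLT by writing $\mathcal M$ as a time-changed Brownian motion.
\end{proof}

\subsection{Proof of the scaling identity}\label{ss:scaling}

We vary the system size $n$ while keeping $n\tau^3$ fixed. The change in the free energy involves unknown overlap moments, but only in a combination that the cavity equation evaluates.

\begin{proof}[Proof of Proposition~\ref{p:scaling}]
For $n_0=\lceil L^{200A}\rceil\le n\le N$, put $\tau_n=L^{-2A}n^{-1/3}$. Let $f_n$ be $\E\log Z_{1-\tau_n}$ for the system of size $n$. By the hypothesis and monotonicity in $t$, we have $-(\log n)^{C_0}\le f_n\le0$. It therefore suffices to prove
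\begin{equation}\label{e:increment}
f_n-f_{n-1}=-\frac1{12n}+O(n^{-6/5})
\end{equation}
and to sum over $n_0<n\le N$.

We work at size $n$ with $\tau=\tau_n$. Since $\tau\ge n^{-1/3-1/100}$, the bound \eqref{e:nulltail} at size $n$ shows that $|R_{12}|\le n^{-3/10}$ except with probability $O(n^{-10})$. So monomials of degree four in $(\tau,\bR)$, and monomials of degree one divided by $n$, have expected absolute value $O(n^{-6/5})$. We write $\simeq$ for equality up to this error. Let $a=3\beta_3^2$ and
\[
m_2=\nu_0(\bR_{12}^2),\qquad m_3=\nu_0(\bR_{12}^3),\qquad m_\triangle=\nu_0(\bR_{12}\bR_{13}\bR_{23}).
\]

First, symmetry between sites gives $\nu(R_{12}^2)=n^{-1}+\nu(\eps_1\eps_2\bR_{12})$. By \eqref{e:cav0} and \eqref{e:cav1}, this reads $m_2\simeq n^{-1}+tm_2+am_3-2m_\triangle$. That is,
\begin{equation}\label{e:SD}
\tau m_2-am_3+2m_\triangle\simeq n^{-1}.
\end{equation}

Next, let $f'$ be the expected free energy of the even part of $H_t$, measured from its annealed value. When the covariance of a Gaussian field varies, this normalized free energy changes at rate $-\frac12$ times the two-replica average of the derivative of the covariance. So \eqref{e:cav1} gives
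\begin{align}
f_n-f'=-\frac12\int_0^1\nu_s(\eps_1\eps_2Q_{12})\,ds&\simeq-\frac14\nu_0(Q_{12}^2)+\frac13\nu_0(Q_{12}Q_{13}Q_{23})\notag\\
&\simeq-\frac{1-2\tau}4m_2-\frac a2m_3+\frac13m_\triangle.\label{e:inc1}
\end{align}

Finally, regard the even part as a field on $\Sigma_{n-1}$. At $\bR_{12}=w$, its covariance exceeds that of the system defining $f_{n-1}$ by
\begin{align*}
\mathcal D(w)&=\tfrac{tn}2\big[\xi(w+\tfrac1n)+\xi(w-\tfrac1n)\big]-(1-\tau_{n-1})(n-1)\,\xi\big(\tfrac{nw}{n-1}\big)\\
&=\frac\tau3\xi(w)-t\theta(w)+\frac1{2n}+O\Big(\frac{|w|+\tau}n\Big).
\end{align*}
Interpolate linearly between the two covariances. We have $|\mathcal D(w)|\le C(w^2+1/n)$. As in \eqref{e:deriv}, expectations of nonnegative functions therefore change by bounded factors, and the expectation of $\mathcal D(\bR_{12})$ changes by $O(n^{-6/5})$. Using $\theta(w)=\frac12w^2+\frac{2a}3w^3+O(w^4)$,
\begin{equation}\label{e:inc2}
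f'-f_{n-1}\simeq-\frac12\nu_0\big(\mathcal D(\bR_{12})\big)\simeq\Big(\frac14-\frac\tau3\Big)m_2+\frac a3m_3-\frac1{4n}.
\end{equation}
The sum of \eqref{e:inc1} and \eqref{e:inc2} is $\frac16(\tau m_2-am_3+2m_\triangle)-\frac1{4n}$. Now \eqref{e:SD} gives \eqref{e:increment}.
\end{proof}

\section{Overlap concentration along characteristics}\label{s:overlaps}

In this section $k\ge4$, so that $\xi'(q)=q+q^2+O(q^3)$.

\subsection{One planted system}

\begin{ppn}\label{p:one}
Let $q\in[q_-,q_+]$, $\tau\in[q/K,1]$ and $h=\tau\xi'(q)$. For $m=2\lceil L^{40}\rceil$,
\[
\|R_{01}-q\|_m=\|R_{12}-q\|_m\lesssim(N\tau)^{-1/2}.
\]
\end{ppn}

\begin{proof}
Write $\delta_{ab}=R_{ab}-q$ and $\rho=\xi'(q)$, and let $|\delta|$ be the maximum over the pairs that occur. Then
\[
Q_{ab}=\rho+t(1+2q)\delta_{ab}+O\big(q^2|\delta|+t|\delta|^2+N^{-1}\big).
\]
By Lemma~\ref{l:cavity}, \eqref{e:phi'} and $k\le5$, the value of $P_{ab}$ at $Q\equiv\rho$ is $q+O(q^{k-1})$. Linearizing there,
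\begin{equation}\label{e:linear}
R_{ab}-P_{ab}=\tau\delta_{ab}-tq(\sigma_a+\sigma_b)+E_{ab},\qquad \sigma_a=\psum_{c\ne a}\delta_{ac}.
\end{equation}
Here the term $2tq\delta_{ab}$ from $Q_{ab}$ has completed the two sums over $c\ne a,b$. Both $|E_{ab}|$ and $|Q|^4$ are $O(q^{k-1}+q^2|\delta|+t|\delta|^2+N^{-1})$.

Since $q\le q_+$ and $k\le5$, we have $q^{k-1}\lesssim\sqrt{q/N}\lesssim\sqrt{\tau/N}$ and $q^2\le\tau\omega^{-1/8}$. By Lemma~\ref{l:apriori} and exchangeability, $\|t|\delta|^2\|_m\le C\tau\omega^{-1/8}\|\delta_{01}\|_m+N^{-1}$. Therefore
\[
\|E_{ab}\|_m+\big\||Q|^4\big\|_m\lesssim\tau\eta,\qquad\text{where }\eta=(N\tau)^{-1/2}+\omega^{-1/8}\|\delta_{01}\|_m.
\]
We now apply Lemma~\ref{l:stein} three times. By \eqref{e:linear}, up to the errors $E_{ab}$, the corresponding functions $Y$ are as follows:
\[
\begin{array}{lll}
\cS=\{0,1,2,3\},\quad&X=S:=\delta_{01}-\delta_{02}-\delta_{13}+\delta_{23},\quad&Y=\tau S;\\[2pt]
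\cS=\{0,1,2\},&X=U:=\delta_{01}-\delta_{02},&Y=(\tau+tq)U-2tqS;\\[2pt]
\cS=\{0,1\},&X=\delta_{01},&Y=\tau\delta_{01}-tq\,(U+\delta_{01}-\delta_{12}).
\end{array}
\]
Note that $q/\tau\le K\lesssim1$, and that $\delta_{01}-\delta_{12}$ has the law of $U$. We obtain in turn $\|S\|_m\lesssim\eta$, $\|U\|_m\lesssim\eta$ and $\|\delta_{01}\|_m\lesssim\eta$. For $A$ large, the second term of $\eta$ can be absorbed into the left side.
\end{proof}

\subsection{Two planted systems}

Replicas of the second system carry primed labels.

\begin{ppn}\label{p:two}
Let $q_-\le q'\le q\le\min(q_+,K^2q')$ and $\tau\in[q/K,1]$. Let $h=\tau\xi'(q)$ and $h'=\tau\xi'(q')$, and let $p_\tau$ solve \eqref{e:p}. For $m=2\lceil L^2\rceil$,
\[
\|R_{11'}-p_\tau\|_m\lesssim\omega^{-1/4}q^2/\tau+q^2+(N\tau)^{-1/2}.
\]
\end{ppn}

\begin{proof}
Write $p=R_{11'}$ and $n=2\lceil L^{40}\rceil$. By Proposition~\ref{p:one}, overlaps within either system, and overlaps with $x^0$, are within some $\delta\lesssim(N\tau)^{-1/2}\lesssim q\omega^{-1/2}$ of $q$ or $q'$ respectively, in $L^n$. For $A$ large, $\delta\le L^{-30}q'$.

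The quantity $N^n\la p^n\ra$ is the inner product of the tensors $\la(x^1)^{\otimes n}\ra$ and $\la(x^{1'})^{\otimes n}\ra$. By Cauchy--Schwarz,
\begin{equation}\label{e:pbound}
\|p\|_n\le\|R_{12}\|_n^{1/2}\,\|R_{1'2'}\|_n^{1/2}\le(1+L^{-30})\sqrt{qq'}.
\end{equation}
The same argument with $x^1-x^2$ in place of $x^1$ gives
\[
\|R_{21'}-p\|_n\le\|R_{13}-R_{14}-R_{23}+R_{24}\|_n^{1/2}\,\|R_{1'2'}\|_n^{1/2}\le C\sqrt{q\delta},
\]
and likewise for $R_{12'}-p$.

For $\cS=\{0,1,1'\}$, Lemma~\ref{l:cavity} gives
\[
P_{11'}=Q_{11'}+Q_{10}Q_{01'}-Q_{12}Q_{21'}-Q_{12'}Q_{2'1'}+O(|Q|^3).
\]
By the preceding estimates, this equals $t(p+p^2)+qq'-t(q+q')p$, up to an error of $L^m$ norm $O(q^3+q\sqrt{q\delta}+N^{-1})$. Let $p_+$ be the larger root of the quadratic equation in \eqref{e:p}. Since $q^3\lesssim\tau q^2$,
\[
p-P_{11'}=\tau p-(q-p)(q'-p)+E=(p_+-p)(p-p_\tau)+E,\qquad \|E\|_m\lesssim q^2\omega^{-1/4}+\tau q^2.
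\]

It remains to exclude the second root. We have $p_+\ge\frac12(q+q'+\tau)\ge\sqrt{qq'}+\tau/2$. Also $\tau/4\ge L^{-25}q$, so \eqref{e:pbound} and Markov's inequality give
\[
\nu\big(p>\sqrt{qq'}+\tau/4\big)\le e^{-L^{14}}.
\]
Replacing $p_+-p$ by $\mu=\max(p_+-p,\tau/4)$ thus changes $\|E\|_m$ by a negligible amount. Lemma~\ref{l:stein} now gives the claim.
\end{proof}

\section{Brownian approximation of the Franz--Parisi potential}\label{s:brownian}

Until \S\ref{ss:persist} we assume $k\ge4$, and all values of $q$ lie in $[q_-,q_+]$. We work under $\P^*$, with the filtration $\cG_t$ generated by $x^0$ and $(H_s)_{s\le t}$. We set $m=2\lceil L^2\rceil$ and $t_q=1-q/K$.

\subsection{Martingale representation}

Let $\E_g$ denote expectation over $g$ only. With $h=\tau\xi'(q)$, define
\[
\bar F_t(q)=\E_g\log Z_{t,h}-\tfrac12N\tau\theta(q),\qquad \kappa_t^q=\E_gG_{t,h}.
\]
At fixed $h$, It\^o's formula gives $\log Z_{t,h}$ the drift $N\la\xi(R_{01})-\frac12\xi(R_{12})\ra$. Integration by parts gives $\partial_h\E_g\log Z_{t,h}=N\E_g\la R_{01}-\frac12R_{12}\ra$. Combining these,
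\begin{equation}\label{e:ito}
\bar F_0(q)=N\phi(q),\qquad d\bar F_t(q)=\sum_x\kappa_t^q(x)\,d\tilde H_t(x)+N\,\E_g\big\la\Delta_q(R_{01})-\tfrac12\Delta_q(R_{12})\big\ra\,dt.
\end{equation}
Let $M(q)$ be the integral of the martingale term over $t\in[1-Kq,t_q]$.

\begin{lem}\label{l:mart}
For all $q'\le q$, w.o.p.,
\begin{gather}
|\bar F_{t_q}(q)-N\phi(q)-M(q)|\le L^{-3}\sqrt\omega,\label{e:mart}\\
\big|[M(q),M(q')]-N\,\E[I(q)I(q')]\big|\le CK^{-1/2}N(qq')^{3/2}.\label{e:bracket}
\end{gather}
\end{lem}

\begin{proof}
The martingale terms in \eqref{e:ito} for $q$ and $q'$ have covariation $N\E_{g,g'}\la\xi(R_{11'})\ra\,dt$. Suppose first that $q\le K^2q'$. By \eqref{e:p}, $p_\tau\le qq'/(\tau+q)$. Moreover,
\[
|\xi(R_{11'})-\tfrac12p_\tau^2|\le C\big(p_\tau|R_{11'}-p_\tau|+|R_{11'}-p_\tau|^2+p_\tau^3\big).
\]
Proposition~\ref{p:two} therefore gives
\[
N\int_{q/K}^1\big\|\xi(R_{11'})-\tfrac12p_\tau^2\big\|_{m/2}\,d\tau\lesssim\omega\,(\omega^{-1/4}+q).
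\]
For $A$ large, it follows that w.o.p.\ the covariation over any subinterval of $\{\tau\ge q/K\}$ is $\frac N2\int p_\tau^2\,d\tau+O(K^{-5}\omega)$.

The integrals $M(q)$ and $M(q')$ share the interval $\tau\in[q/K,Kq']$. Outside it,
\[
\int_0^{q/K}p_\tau^2\,d\tau\le\frac{q\,q'^2}K,\qquad \int_{Kq'}^\infty p_\tau^2\,d\tau\le\frac{(qq')^2}{q+Kq'}\le\frac{(qq')^{3/2}}{\sqrt K}.
\]
So \eqref{e:bracket} follows from \eqref{e:Gamma}. If instead $q>K^2q'$, the bracket vanishes and $\E[I(q)I(q')]\le qq'^2\le(qq')^{3/2}/K$, so \eqref{e:bracket} holds again.

Taking $q'=q$ shows that the martingale term over $\tau\ge Kq$ has bracket at most $2\omega/K$ w.o.p. It is thus $O(L^{-11}\sqrt\omega)$ w.o.p. Finally, $\Delta_q(u)\le C(u-q)^2$. By Proposition~\ref{p:one}, the total drift in \eqref{e:ito} has $L^{m/2}$ norm $\lesssim\int_{q/K}^1d\tau/\tau\lesssim1$. This proves \eqref{e:mart}.
\end{proof}

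\subsection{From characteristics to the partition function}

Fix $T=1+\lambda q_N^{k-2}$. Define $r=r(q)$ and $\zeta(q)$ by
\[
(T-t_q)\xi'(r)=(1-t_q)\xi'(q),\qquad \zeta(q)=\tfrac N2\big[(1-t_q)\theta(q)-(T-t_q)\theta(r)\big].
\]
The derivative of $(T-t_q)\theta(r)$ in $T$ is $-\xi(r)$. Hence
\begin{equation}\label{e:r}
|r-q|\le CK|T-1|=o(q_-),\qquad \zeta(q)=\tfrac N2(T-1)\xi(\tilde r)\ \text{ for some $\tilde r$ between $q$ and $r$}.
\end{equation}
In particular, $r=q$ and $\zeta=0$ when $\lambda=0$.

\begin{lem}\label{l:sandwich}
For every $q$, w.o.p.,
\[
\log Z_T(r)-L^{-3}\sqrt\omega\le\bar F_{t_q}(q)+\zeta(q)\le\log Z_T+L^{-3}\sqrt\omega.
\]
\end{lem}

\begin{proof}
Write $t=t_q$, $h=\tau\xi'(q)$, $v=N(T-t)\theta(r)$ and $\eta=L^{-3}\sqrt\omega$. Regard $\E_g\log Z_{t,h}$ as the value at $x^0$ of a function $\mathcal F$ on $\Sigma_N$ that is determined by $H_t$. The middle term in the lemma is $\mathcal F(x^0)-v/2$.

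We have $|\nabla_g\log Z_{t,h}|^2=hN\la R_{12}\ra$. The Gaussian inequality $\|f-\E_gf\|_m\le C\sqrt m\,\||\nabla_gf|\|_m$ of \cite{Pis} and Proposition~\ref{p:one} give $\|\log Z_{t,h}-\mathcal F(x^0)\|_m\le CL\sqrt{\omega/K}$. Also $v\le C\omega/K$. Hence, w.o.p.,
\begin{equation}\label{e:conc}
|\log Z_{t,h}-\mathcal F(x^0)|\le\eta/8,\qquad\sqrt v\,|z|\le\eta/8.
\end{equation}

\emph{First inequality.} Condition on $\cG_t$. Apply \eqref{e:kahane} with $\sigma=T-t$, the function $f(w)=\min(1,w/a)$, and
\[
\mu(x)=e^{N\sigma\xi(r)}W_t(x)\mathbf 1\{R(x,x^0)=r\}.
\]
Since $N\sigma\xi(r)=hNr-v$, we obtain
\[
\E^*\min\big(1,e^{\sqrt vz-v/2}Z_T(r)/a\big)\le\E^*\min\big(1,e^{-v}Z_{t,h}/a\big)
\]
for any $\cG_t$-measurable $a>0$. For $\log a=\mathcal F(x^0)-v+\eta/2$, the right side is negligible by \eqref{e:conc}. This proves the first inequality.

\emph{Second inequality.} Here the comparison is made in the unplanted model, so we first localize the signal. For $j\in\mathbb Z$, let $\Sigma^j=\{x:\lfloor\mathcal F(x)\rfloor=j\}$. Let $Z_T^j$ and $Z_{t,h}^j$ be the partition functions restricted to $\Sigma^j$, and put $J=\lfloor\mathcal F(x^0)\rfloor$.

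Conditionally on $H_t$, apply \eqref{e:kahane} with $\mu=W_t\mathbf 1_{\Sigma^j}$ and $f(w)=\min(w,e^{j-\eta/2})$. Take expectations, sum over $j$, and use \eqref{e:plant} on both sides. The factor $e^{\sqrt vz-v/2}$ shifts $z$ by $\sqrt v$, and we obtain
\[
\E^*\min\big(1,\ e^{J-\eta/2-\sqrt vz-v/2}/Z_T^J\big)\le\E^*\min\big(1,\ e^{J-\eta/2}/Z_{t,h}^J\big).
\]
Since $G_{t,h}$ is the posterior law of $x^0$, for each $j$ we have
\[
\P^*\big(J=j,\ G_{t,h}(\Sigma^j)\le e^{-\eta/8}\big)\le e^{-\eta/8}.
\]
Moreover $|J|\le\max|H_t|+CN\le N^2$ w.o.p. So w.o.p.\ $\log Z^J_{t,h}\ge\log Z_{t,h}-\eta/8\ge J-\eta/4$, and the right side above is negligible. Consequently, w.o.p.,
\[
\log Z_T\ge\log Z_T^J\ge J-\eta/2-\sqrt vz-v/2\ge\mathcal F(x^0)-v/2-\eta.\qedhere
\]
\end{proof}

\subsection{Strong approximation}

We also need the approximation under the reweighted law
\[
d\Q=\frac{\Phi}{\E^*\Phi}\,d\P^*.
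\]
By \eqref{e:plant} and Theorem~\ref{t:bulk}, $\E^*\Phi=\E[Z_{t_0}\Phi]\in[\frac12,1]$. Hence $\Q\le2N\P^*$, and events that hold w.o.p.\ under $\P^*$ also do so under $\Q$.

\begin{lem}\label{l:drift}
Under $\Q$, the drift of the stochastic integral $M(q)$ is w.o.p.\ at most $L^{-3}\sqrt\omega$ in absolute value.
\end{lem}

\begin{proof}
Let $t\in[1-Kq,t_q]$, so that $t<t_0$ and $N^{1/3}\tau\ge L^{A-24}$. The derivative of $\log\Phi$ in $H_{t_0}(x)$ is $-\Phi W_{t_0}(x)$, and $\Phi W_{t_0}\le G_{t_0}$. By the Clark--Ocone and Girsanov formulas, the drift at time $t$ is $-b_t$, where
\[
0\le b_t\le N\,\E_\Q\Big[\sum_{x,x'}G_{t_0}(x)\kappa_t^q(x')\,\xi(R(x,x'))\,\Big|\,\cG_t\Big].
\]
Let $u=LN^{-1/3}$ and $\chi_t=(G_{t_0}\otimes\kappa_t^q)(|R|\ge u)$. We claim that $\E^*\chi_t$ is negligible. Given this, w.o.p.
\[
\int b_t\,dt\le Nu^2Kq+1=L^{26}\omega^{1/3}+1,
\]
which proves the lemma for $A$ large.

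To prove the claim, note that $Z_{t_0}\ge e^{-L^2}$ w.o.p.\ by \eqref{e:plant}. By Corollary~\ref{c:zero}(a), $Z_t\le e^{L^3}$ w.o.p., and $\E^*G_{t_0}(|R_{01}|\ge N^{-1/3})$ is negligible. For $x$ with $|R(x,x^0)|<N^{-1/3}$,
\[
\E^*[W_{t_0}(x)\mid\cG_t]=W_t(x)\,e^{N(t_0-t)\xi(R(x,x^0))}\le Z_tG_t(x)\,e^{N^{1/3}\tau}.
\]
Thus, up to a negligible term,
\[
\E^*\chi_t\le e^{L^2+L^3+N^{1/3}\tau}\ \E^*(G_t\otimes\kappa_t^q)(|R|\ge u).
\]
By the tower property, $\E^*[\kappa_t^q\mid H_t]=G_t$. So the last expectation equals $\E^*G_t(|R_{01}|\ge u)$. Since $u\le\tau$, Corollary~\ref{c:zero}(a) bounds it by $(N+1)e^{-cL^2N^{1/3}\tau}$. This proves the claim.
\end{proof}

\begin{ppn}\label{p:approx}
Let $\cQ\subset[q_-,q_+]$ be a deterministic set of at most $N+1$ points. Under either $\P^*$ or $\Q$, an extension of the probability space carries an integrated Brownian motion $I$ such that w.o.p., for all $q\in\cQ$,
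\[
\log Z_T(r(q))-L^{-2}\sqrt\omega\le N\phi(q)+\zeta(q)+\sqrt N\,I(q)\le\log Z_T+L^{-2}\sqrt\omega.
\]
\end{ppn}

\begin{proof}
Let $\hat M(q)$ be the martingale part of $M(q)$ under the chosen law. It has the same brackets as $M(q)$. By Lemmas~\ref{l:mart}--\ref{l:drift}, it suffices to construct $I$ with $|\hat M(q)-\sqrt NI(q)|\le CL^{-5/2}\sqrt\omega$ w.o.p.

Consider the grid of points $q_j=q_-(1+L^{-4})^j\le q_+$, of which there are $d\le L^5$. Let $(X_t)_{t\le1}$ be the $\mathbb R^d$-valued martingale with terminal coordinates $\hat M(q_j)/\sqrt{\omega(q_j)}$. Let $\Gamma$ be the covariance matrix of $(I(q_j)q_j^{-3/2})_j$. By \eqref{e:bracket}, w.o.p.,
\[
\|[X]_1-\Gamma\|_{\mathrm{op}}\le CdK^{-1/2}\le\eta:=CL^{-7}.
\]
Let $\varsigma$ be the first time at which $\Gamma+2\eta\,\mathrm{Id}-[X]_t$ fails to be positive definite, or $\varsigma=1$ if there is none. Given the path of $X$, let $X'$ be a centered Gaussian vector with covariance $\Gamma+2\eta\,\mathrm{Id}-[X]_\varsigma$.

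For $w\in\mathbb R^d$, the process $\exp(\mathrm i\,w\cdot X_t+\frac12w^\top[X]_tw)$ stopped at $\varsigma$ is a bounded martingale. It follows that $X_\varsigma+X'$ has law exactly $\mathcal N(0,\Gamma+2\eta\,\mathrm{Id})$. On an extended space, we may therefore write it as $(I(q_j)q_j^{-3/2})_j$ plus a vector with law $\mathcal N(0,2\eta\,\mathrm{Id})$. W.o.p., $\varsigma=1$ and the covariance of $X'$ is at most $3\eta\,\mathrm{Id}$. So all coordinates of the two added vectors are $O(L\sqrt\eta)$ w.o.p. This is the required bound on the grid.

For $q\in\cQ$, let $q_j$ be the largest grid point not exceeding $q$. The variance of $\sqrt N(I(q)-I(q_j))$ is at most $L^{-8}\omega$. By \eqref{e:bracket}, the bracket of $\hat M(q)-\hat M(q_j)$ is $O(L^{-8}\omega)$ w.o.p. Both differences are thus $O(L^{-3}\sqrt\omega)$ w.o.p. A union bound completes the proof.
\end{proof}

\subsection{Proof of the persistence estimate}\label{ss:persist}

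\begin{proof}[Proof of Proposition~\ref{p:persist}]
If $k=3$, then $\pi_N=1$. Part (a) follows from Corollary~\ref{c:zero}(b), and part (b) from $\E^*\Phi\le1$.

Let $k\ge4$, and apply Proposition~\ref{p:approx} with $\lambda=0$ and $\cQ=\cQ_N\cap[q_-,q_+]$. The process $\tilde I(u)=\sqrt N\,I(N^{-1/3}u)$ is again an integrated Brownian motion. In the variable $u=N^{1/3}q$, we have $\sqrt\omega=u^{3/2}$, and the range is $[L^A,LU]$ with $U=N^{1/3}q_N=\pi_N^{-4}$.

Let $w(u)=4L^{-2}\big((1+u)^{3/2}-1-\frac32u\big)$. Then $w(0)=w'(0)=0$ and
\[
\int_0^Nw''(u)^2\,du\le10L^{-3},\qquad w(u)\ge3L^{-2}u^{3/2}+1\quad\text{for }u\ge L^A.
\]
By the Cameron--Martin formula, shifting $\tilde I$ by $\pm w$ on $[0,N]$ changes the probability of any event by at most a factor of $2$, up to a negligible additive term.

(a) By \ref{G5}, the event that $\tilde I\le1-w$ on $[0,LU]$ has probability at least $c(LU)^{-1/4}$. On this event, up to negligible probability, Proposition~\ref{p:approx} and $\phi\le0$ give
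\[
\log Z_1(q)\le-2L^{-2}\sqrt\omega\le-L^{3A/2-2}\qquad\text{for all }q\in\cQ.
\]
Corollary~\ref{c:zero}(c) handles the other overlaps with $|r|>q_-$. Summing over $r$ shows that $\mathcal E$ holds.

(b) We argue under either $\P^*$ or $\Q$. For $q\le2q_N/L$, we have $N|\phi(q)|\le CL^{-5/2}\sqrt\omega$. Also, w.o.p., $\tilde I$ varies by less than $1$ over every interval of length $2N^{-2/3}$ in $[0,LU]$. So, up to negligible probability, Proposition~\ref{p:approx} shows that $\log Z_1\le L^3$ implies $\tilde I\le w$ on $[L^A,U/L]$. By the shift, this has probability at most
\[
2\,\P\big(\tilde I\le1\text{ on }[L^A,U/L]\big)\le2\,\frac{\P(\tilde I\le1\text{ on }[0,U/L])}{\P(\tilde I\le1\text{ on }[0,L^A])}\le L^C\pi_N,
\]
plus a negligible term. The first inequality is \ref{G2}, extended to continuous paths by approximation, and the second is \ref{G5}. Since $\E^*\Phi\le1$, the bounds under the two laws give (b).
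\end{proof}

\subsection{Proof of the planted scaling limit}

\begin{proof}[Proof of Theorem~\ref{t:planted}]
Almost surely $V(u)\to-\infty$ as $u\to\infty$. By scaling and Blumenthal's zero-one law, $\limsup_{u\to0}I(u)u^{-3/2}>0$, so $\max V>0$. A continuous Gaussian process on $[0,\infty)$ whose increments all have positive variance almost surely has at most one maximizer \cite[Lemma 2.6]{KP}. This proves the claims about $V$.

By \eqref{e:r} and continuity, every $r\in\cQ_N\cap[2q_-,q_+/2]$ equals $r(q)$ for some $q\in[q_-,q_+]$. Apply Proposition~\ref{p:approx} under $\P^*$ to these values of $q$. Put $a_N=Nq_N^k=\sqrt{Nq_N^3}$ and
\[
V_N(u)=a_N^{-1}\sqrt N\,I(q_Nu)+\tfrac\lambda4u^2-c_\xi u^k.
\]
This process has the law of $V$. We have $L^{-2}\sqrt\omega\le L^{-1/2}a_N$ for $q\le q_+$. Using also Lemma~\ref{l:order} and \eqref{e:r}, we find that with probability $1-o(1)$, uniformly over these $r$,
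\[
a_N^{-1}\log Z_T(r)-o(1)\le V_N(r/q_N)\le a_N^{-1}\log Z_T+o(1).
\]
By Corollary~\ref{c:zero}(c), all other overlaps together contribute at most $e^{o(a_N)}$ to $Z_T$.

There are at most $N+1=e^{o(a_N)}$ overlaps, and the points $r/q_N$ become dense in $(0,\infty)$. Hence $a_N^{-1}\log Z_T-\max V_N\to0$ in probability. Let $u_N$ be the maximizer of $V_N$, and fix $\eps>0$. The gap between $\max V_N$ and
\[
\max\Big(0,\ \sup_{|u-u_N|\ge\eps}V_N(u)\Big)
\]
is almost surely positive, and its law does not depend on $N$. It follows that $G_T(|R_{01}/q_N-u_N|\ge\eps)\to0$ in probability. This gives the joint convergence.
\end{proof}

\end{document}
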